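# A polynomial-time approximation scheme for degree-bounded Euclidean spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time approximation scheme (PTAS) for the minimum spanning tree of maximum degree three, or of any other maximum degree, in Euclidean space of fixed dimension. Only a quasi-polynomial scheme was known, even in the plane. Our scheme is deterministic and obeys the degree bounds exactly. It works in every doubling metric, with arbitrary individual bounds $b(v)\ge2$. The exponent of its running time is an absolute constant.

## 1. Introduction

Let $(X,d)$ be a finite metric space with an integer $b(v)\ge 2$ at each point. A spanning tree $T$ is *feasible* if $\deg_T(v)\le b(v)$ for all $v$. Let $\mathrm{OPT}$ be the least weight of a feasible tree. The classical case has $X\subset\mathbb R^k$ and $b\equiv3$ or $b\equiv4$. Both versions are NP-hard in the plane, by Papadimitriou and Vazirani [14] and Francke and Hoffmann [8] respectively.

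### Previous results

Most work bounds the weight of a feasible tree by a multiple of the weight of the unrestricted minimum spanning tree (MST). After Khuller, Raghavachari and Young [12], Chan [5] and Zbarsky [18], the best factors are these:

| Setting | Factor | Source |
|---|---|---|
| plane, degree 3 | 1.402 | Chan [5] |
| plane, degree 4 | 1.1381 | Jothi and Raghavachari [11] |
| any dimension, degree 3 | 1.514 | Han, Ismailescu and Kim [10] |

Comparison with the MST cannot give factors close to 1. For degree 3, the ratio of $\mathrm{OPT}$ to the MST can exceed $1.103$ in the plane [12] and $1.447$ in high dimension [18].

Relative to $\mathrm{OPT}$ itself, combining Singh and Lau [17] with Fekete et al. [6] gives the factor $b/(b-1)$ for a uniform bound $b$ in any metric.

For the traveling salesman problem, which is essentially the case $b\equiv2$, approximation schemes are known in fixed dimension [1] and in doubling metrics [3, 9]. A scheme for degree-bounded trees was announced in the conference version of [1], but the claim was later withdrawn. Arora and Chang [2] then gave a scheme in the plane with running time $n^{\operatorname{polylog} n}$ for fixed $\varepsilon$. To my knowledge, the existence of a PTAS has remained open, even for degree 3 in the plane.

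### New results

**Theorem 1.** *There is a deterministic algorithm that takes a finite metric with rational distances and doubling dimension at most $D$, bounds $b(v)\ge2$, and $\varepsilon\in(0,1/2)$, and returns a feasible tree of weight at most $(1+\varepsilon)\mathrm{OPT}$. On inputs of length $L$ it runs in time*
$$2^{(2^D/\varepsilon)^{O(D)}}\cdot L^{O(1)}.$$

**Corollary 2.** *For every fixed $k$ and every $b\ge2$, the minimum spanning tree of maximum degree $b$ in $\mathbb R^k$ has a deterministic PTAS.*

The corollary follows because subsets of $\mathbb R^k$ have doubling dimension $O(k)$. To make the distances rational, round them up to multiples of a rational number smaller than $\varepsilon$ times the minimum distance. This preserves the triangle inequality and the dimension bound $O(k)$.

### Method

Schemes for tours rely on patching: if many edges leave a small region, their loose ends can be paired up cheaply. Merging the branches of a tree instead requires vertices with spare degree, and these may be far away.

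We first replace trees by families of directed walks, in which each open walk consumes one unit of spare degree (Section 3). The main new step, Theorem 6, shows that some near-optimal family is *thin*: every ball of radius $r$ meets only a bounded number of open walks of length at least $r$. Thinness lets us split the input into independent sparse instances (Section 5), which we solve by dynamic programming (Section 6).

Several tools are borrowed. The exchange in Lemma 3 is the "adoption" of Fekete et al. [6]. The removal of dense balls and the use of net-respecting edges follow Bartal, Gottlieb and Krauthgamer [3]. The use of light spanners follows Rao and Smith [15] and Gottlieb [9].

## 2. Conventions

Let $n=|X|\ge2$, and take $D\ge1$ to be an integer. Balls $B(c,r)$ are closed. Doubling dimension at most $D$ means that every ball is covered by $2^D$ balls of half the radius.

We assume that $1/\varepsilon$ is an integer larger than a suitable absolute constant. We prove the factor $1+O(\varepsilon)$, which suffices after rescaling $\varepsilon$. All constants in $O(\cdot)$ are absolute.

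Write $w(\cdot)$ for total edge length and $\operatorname{mst}(S)$ for the MST weight of $S$. We use two standard facts.

* **Packing.** Let $0<t\le R$, and let $S$ lie in a ball of radius $R$. Any subset of $S$ with pairwise distances at least $t$ has at most $(4R/t)^D$ points. Hence $S$ is covered by that many balls of radius $t$ centered in $S$.
* **Shortcutting.** Every set $S'$ has a Hamiltonian path of length at most $2\operatorname{mst}(S')$. Hence $\operatorname{mst}(S)\le2\operatorname{mst}(S')$ for $S\subseteq S'$.

A *$t$-spanner* is a graph on the points whose path metric is at most $t$ times the given metric. Apart from textbook facts, we use one external result.

**Light spanner theorem** (Borradaile, Le and Wulff-Nilsen [4]). *Every finite metric of doubling dimension at most $D$ has a $(1+\varepsilon)$-spanner whose weight is at most $\varepsilon^{-O(D)}$ times that of its MST.*

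## 3. From trees to walks

An *instance* is a triple $I=(Y,o,a)$, where $Y\subseteq X$, $o\in Y$ is the root, and $a:Y\to\mathbb Z_{\ge0}$. We say that $v$ holds $a(v)$ *tokens*.

A *walk* $P$ is a finite sequence of points. Its consecutive pairs are its *arcs*, with loops ignored, and $|P|$ is their total length. A walk *meets* a set if one of its vertices lies in that set.

A *cover* of $I$ is a finite family of walks in $Y$, each labeled open or closed, such that:

1. every closed walk ends where it starts;
2. at most $a(v)$ open walks start at $v$;
3. every point of $Y$ is reachable from $o$ along the arcs of the family.

The cost of a cover is its total length, and $\operatorname{opt}(I)$ is the least cost. A doubled MST gives a cover, and $\operatorname{opt}(I)\ge\operatorname{mst}(Y)$.

To *close* an open walk, append an arc from its end to its start and relabel it. This frees its token and adds at most the length of the walk to the cost.

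**Lemma 3.** *Fix $o\in X$. Put $a(o)=b(o)$, and $a(v)=b(v)-2$ for $v\ne o$. Then $\operatorname{opt}(X,o,a)=\mathrm{OPT}$. Any cover can be converted in polynomial time into a feasible tree of no greater weight.*

*Proof.* Orient a feasible tree away from $o$. At each nonroot vertex that has children, link the incoming arc to one outgoing arc. This partitions the tree into open walks that form a cover.

Conversely, the arcs of a cover form a directed multigraph with $\operatorname{out}(v)-\operatorname{in}(v)\le a(v)$ for all $v$. Split it into a spanning arborescence $T$ rooted at $o$ and a multiset $F$ of remaining arcs. Each nonroot vertex has indegree one in $T$, so
$$\deg_T(v)+\operatorname{out}_F(v)-\operatorname{in}_F(v)\le b(v)\qquad(v\in X).\tag{1}$$

Now regard $T$ as undirected. If $\deg_T(v)>b(v)$, then $F$ contains an arc $u\to v$ by (1). Choose a neighbor $x$ of $v$ in $T$ that is not on the $T$-path from $v$ to $u$. Replace $vx$ by $ux$ in $T$, and delete $u\to v$ from $F$.

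Then $T$ is still a spanning tree and (1) still holds. By the triangle inequality, $w(T)+w(F)$ does not increase. Each step deletes an arc of $F$, so the process ends with a feasible tree. ∎

**Lemma 4.** *Let $E$ be a multiset of undirected edges, and let the nonempty set $Z$ contain all its odd-degree vertices. One can add edges within $Z$, of total length at most $2\operatorname{mst}(Z)$, so that $Z$ lies in one component and all degrees are even.*

*Proof.* Add an MST of $Z$. The odd vertices now form an even subset of $Z$. Pair them, and add the sum modulo 2 of the tree paths joining the pairs. ∎

After applying Lemma 4, we take an Euler tour of each component as a closed walk. Any two points of $Z$ are then reachable from each other, and so are the two ends of any edge of $E$. No tokens are used.

## 4. Thin covers

A cover is *$K$-thin* if, for every $z\in X$ and $r>0$, at most $K$ open walks of length at least $r$ meet $B(z,r)$.

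We first control open walks of comparable length. For $\Lambda\ge1$ put $\kappa(\Lambda)=(48\Lambda/\varepsilon)^{D+1}$.

**Lemma 5.** *Every cover can be changed, at a cost factor of at most $1+2\varepsilon$, into a cover with the following two properties.*

* *Its open walks form a subfamily of the original open walks.*
* *For all $z\in X$, $t>0$ and $\Lambda\ge1$, at most $\kappa(\Lambda)$ open walks with length in $[t,2t]$ meet $B(z,\Lambda t)$.*

*Proof.* Suppose a nonempty family $\mathcal P$ of open walks has a set $Z$ of endpoints (starts and ends) with
$$\operatorname{mst}(Z)\le\varepsilon\sum_{P\in\mathcal P}|P|.$$
Use Lemma 4 to replace $\mathcal P$ by closed walks. Repeat while such a family exists. Each open walk is removed at most once, which gives the cost bound.

Afterwards, suppose $k\ge1$ open walks with length in $[t,2t]$ meet $B(z,\Lambda t)$. Their endpoint set $Z$ lies in $B(z,3\Lambda t)$. Cover $Z$ by at most $(48\Lambda/\varepsilon)^D$ balls of radius $\varepsilon t/4$ centered in $Z$. Joining each endpoint to a center, and then joining the centers, gives
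$$\varepsilon kt<\operatorname{mst}(Z)\le \varepsilon kt/2+6\Lambda t\,(48\Lambda/\varepsilon)^D.$$
Thus $k\le\kappa(\Lambda)$. ∎

A ball may still meet open walks of many different scales. To remove them, we close short walks and use their tokens to cut long walks in two.

**Theorem 6.** *Every instance $I$ has a $K$-thin cover of cost at most $(1+O(\varepsilon))\operatorname{opt}(I)$, where $K=\varepsilon^{-O(D)}$.*

*Proof.* Start with an optimal cover, and discard its open walks of length zero.

**Step 1: splitting.** Declare all open walks *active*. Repeatedly select a shortest active walk $Q$, which then ceases to be active. Let $s$ be its start and let $t=|Q|$.

Look for an active walk $P$ and an occurrence on $P$ of a vertex $z\in B(s,3t)$ that divides $P$ into an initial part $P^-$ and a final part $P^+$, both of length at least $t/\varepsilon$.

* If there is one, perform a *split*. Close $Q$, and shorten $P$ to $P^-$. Create a new active walk consisting of the arc $s\to z$ followed by $P^+$. This walk uses the token freed by $Q$.
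* If there is none, call $Q$ *settled* and leave it open.

No arc is lost, so the family remains a cover. The selected lengths $t$ never decrease.

Only the first arc of an active walk can be new, and a new arc has length at most $3t<t/\varepsilon$. Hence every active walk contains an original arc. Each selection removes an original arc from the active family, so the process terminates.

Let $S$ be the sum of $t$ over all splits. A walk created by a split at value $t$ still has length at least $t/\varepsilon$ when it is selected, because later splits use values $t'\ge t$. Different splits create different walks. The lengths of all walks at the moment of their selection sum to at most $\operatorname{opt}(I)+3S$. Therefore
$$S/\varepsilon\le\operatorname{opt}(I)+3S,$$
and so $S\le2\varepsilon\operatorname{opt}(I)$. A split adds at most $t+3t$ to the cost, so Step 1 adds at most $8\varepsilon\operatorname{opt}(I)$.

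The open walks are now exactly the settled ones. They have the following property.

> **(E)** Let $Q$ and $P$ be open, let $s$ be the start of $Q$, and suppose $t=|Q|<|P|$. If $P$ meets $B(s,3t)$, then an endpoint of $P$ lies in $B(s,2t/\varepsilon)$.

Indeed, when $Q$ was settled, every occurrence of a point of $B(s,3t)$ on an active walk was less than $t/\varepsilon$ from an endpoint, measured along that walk.

A later split takes place at least $t/\varepsilon$ from both endpoints. So it does not take place at such an occurrence, and it does not separate such an occurrence from its nearby endpoint. The only vertex it adds is a start. The statement therefore remains true until $P$ is selected, which happens after $Q$ is selected. Since $3t+t/\varepsilon\le2t/\varepsilon$, (E) follows.

**Step 2: one scale at a time.** Apply Lemma 5. Property (E) persists, since open walks are only removed.

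**Step 3: clearing the endpoints.** Put $M=\kappa(4/\varepsilon)$ and $\eta=\varepsilon/M$. Mark an open walk $Q$ if some open walk $P$ satisfies $|Q|\le\eta|P|$ and has an endpoint within $2|Q|/\varepsilon$ of the start of $Q$. Close all marked walks simultaneously.

To bound the cost, fix $P$ and one of its endpoints $e$. For $i\ge1$ let $\tau_i=2^{-i}\eta|P|$. Every walk with length in $[\tau_i,2\tau_i]$ that is marked because of $(P,e)$ meets $B(e,4\tau_i/\varepsilon)$. By Step 2 there are at most $M$ such walks. So the walks marked because of $(P,e)$ have total length at most
$$\sum_{i\ge1}2\tau_iM=2\varepsilon|P|.$$
Step 3 therefore increases the cost by a factor of at most $1+4\varepsilon$.

**Thinness.** Consider the remaining open walks of length at least $r$ that meet $B(z,r)$. Let $Q$ be a shortest one, with start $s$ and length $t\ge r$. All of these walks meet $B(s,t+2r)\subseteq B(s,3t)$.

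If one of them had length at least $t/\eta$, then $Q$ would have been marked, by (E). Hence all their lengths lie in $[t,t/\eta)$. By Step 2, each dyadic range of lengths contains at most $\kappa(1)$ of them. We may take $K=\kappa(1)\lceil\log_2(1/\eta)\rceil$. ∎

## 5. Reduction to sparse instances

Call an instance $(Y,o,a)$ *$\sigma$-sparse* if $\operatorname{mst}(S)\le\sigma\operatorname{diam}(S)$ for every nonempty $S\subseteq Y$.

**Theorem 7.** *There is $\sigma=(2^D/\varepsilon)^{O(D)}$ with the following property. From $I=(X,o,a)$ one can compute at most $n$ instances $I_1,I_2,\dots$, each $\sigma$-sparse, with*
$$\sum_k\operatorname{opt}(I_k)\le(1+O(\varepsilon))\operatorname{opt}(I).$$
*Any covers of the $I_k$ can be combined into a cover of $I$ at additional cost $O(\varepsilon)\operatorname{opt}(I)$. Both operations take time polynomial in $\sigma$ and the size of their input.*

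### 5.1 Nets

For integers $j$ with $2^j$ at most the minimum distance, let $N_j=X$ and $p_j(x)=x$. For larger $j$, let $N_j$ be a maximal subset of $N_{j-1}$ that contains $o$ and has pairwise distances at least $2^j$. Let $p_j(x)$ be the point of $N_j$ nearest to $p_{j-1}(x)$, with ties broken consistently. Then
$$d(x,p_j(x))<2^{j+1},\qquad p_j\circ p_i=p_j\quad(i\le j).$$

Put $h_j=24\cdot2^j/\varepsilon$. The *level* of a pair $u\ne v$ is the integer $i$ with $h_{i-1}<d(u,v)\le h_i$.

An edge $uv$ is *$j$-good* if $u,v\in N_i$ for every $i\ge j$ with $d(u,v)>h_i$. A $j$-good edge is also $(j+1)$-good.

**Lemma 8.** *If $N_j\subseteq Y$, then any $u,v\in Y$ are joined by a walk of $j$-good edges in $Y$ of length at most $(1+\varepsilon)d(u,v)$.*

*Proof.* Induct on $d(u,v)$. If $d(u,v)\le h_j$, use the edge itself. Otherwise let $i>j$ be its level.

The edge $p_i(u)p_i(v)$ has length at most $d(u,v)+2^{i+2}\le h_{i+1}$, so it is $j$-good. Join $u$ to $p_i(u)$ and $p_i(v)$ to $v$ by induction. The total length is at most
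$$d(u,v)+12\cdot2^i=d(u,v)+\varepsilon h_{i-1}\le(1+\varepsilon)d(u,v).\qquad∎$$

### 5.2 The algorithm

With $K$ from Theorem 6, set
$$m=64^D/\varepsilon,\qquad r_j=6mh_j,\qquad \nu=(1728m/\varepsilon)^D,$$
$$K'=(72m)^DK,\qquad q=K'\nu/\varepsilon,\qquad \sigma=64^Dq.$$

Maintain a current instance $(Y,o,a)$, initially $I$. Process rounds $j$ in increasing order. Rounds with $r_j$ below the minimum distance do nothing, and the last round is the first with $r_j\ge\operatorname{diam}X$.

In round $j$ write $r=r_j$ and $h=h_j$. While some $c\in Y$ satisfies
$$\operatorname{mst}(Y\cap B(c,r))>qr,$$
perform the following *step*.

1. Let $N=N_j\cap B(c,3r)$. For $0\le k<m$ let
$$\rho_k=r+6hk,\qquad W_k=\{y\in Y:|d(c,y)-\rho_k|\le2h\}.$$
2. Choose $k$ minimizing $\operatorname{mst}(W_k\cup N)$. Put
$$\rho=\rho_k,\qquad Z=W_k\cup N,\qquad C=Y\cap B(c,\rho),\qquad U=C\setminus Z.$$
3. Output the *piece* $J$. Its point set is $C\cup Z$, its root is any point of $Z$, and its tokens are the current tokens in $C$.
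4. Continue with $(Y',o,a')$, where $Y'=Y\setminus U$ and
$$a'(y)=a(y)\,\mathbf 1[y\notin C]+\min\Big\{K',\sum_{v\in C:\ p_j(v)=y}a(v)\Big\}.$$

After the last round, output the current instance as well.

No point of $N_j$ is deleted in round $j$ or earlier. So $o\in N_j\subseteq Y$ throughout round $j$. By packing, $|N|\le\nu$. The sets $C$ and $W_k$ lie in $B(c,2r)$, and $p_j$ maps this ball into $N$.

**Lemma 9.** *Every output instance is $\sigma$-sparse. In every step,*
$$\operatorname{opt}(J)>qr/2,\qquad \operatorname{mst}(Z)\le48\varepsilon qr,\qquad U\ne\emptyset.\tag{2}$$

*Proof.* We claim that during round $j$, every $S\subseteq Y$ with $0<\operatorname{diam}S\le8r_j$ satisfies $\operatorname{mst}(S)\le\sigma\operatorname{diam}S$.

Choose $i<j$ with $8r_i<\operatorname{diam}S\le16r_i$. Cover $S$ by at most $64^D$ balls of radius $r_i$ centered in $S$. At the end of round $i$, the points then present in each of these balls had MST weight at most $qr_i$. Joining these trees and shortcutting gives
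$$\operatorname{mst}(S)\le2\cdot64^D(q+16)r_i\le\sigma\operatorname{diam}S.$$
This proves the claim. It applies to all subsets of a piece, since a piece lies in $B(c,3r)$. It also applies to all subsets of the final instance.

Since $C$ contains $Y\cap B(c,r)$, shortcutting gives $\operatorname{opt}(J)\ge\operatorname{mst}(C\cup Z)>qr/2$.

By the claim, $Y\cap B(c,2r)$ has a Hamiltonian path of length at most $8\sigma r$. Partition its vertices into at most $9\sigma r/h$ consecutive subpaths, each of length less than $h$. Each subpath meets at most one $W_k$. Hence some $W_k$ meets at most $9\sigma r/(hm)$ subpaths.

Join each of these subpaths to $N$ by an edge of length at most $h$, and connect $N$ at cost at most $6r\nu$. Shortcutting gives
$$\operatorname{mst}(Z)\le36\sigma r/m+12\nu r\le48\varepsilon qr.$$
This is less than $qr/2$. Hence $Z\ne C\cup Z$, that is, $U\neq\emptyset$. ∎

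There are therefore at most $n-1$ steps. The number of rounds that must be examined is polynomial in the input length, so the algorithm has the stated running time.

### 5.3 Combining covers

Consider one step. Take the union of a cover of $J$ and a cover of $(Y',o,a')$. Every point of $Y$ is reachable from $o$, because the root of $J$ lies in $Z\subseteq Y'$. It remains to correct the use of tokens.

Each token of $a'$ is either an old token outside $C$ or a copy, placed at $p_j(v)$, of a token at some $v\in C$. Distinct copies correspond to distinct tokens, and there are at most $K'\nu$ copies.

If an open walk uses a copy, prefix it with the arc $v\to p_j(v)$ and give it the original token. If a walk in the cover of $J$ was using that token, close that walk. Closing costs at most $6r$, since the piece lies in $B(c,3r)$.

We obtain a cover of $(Y,o,a)$. By (2), the additional cost is at most
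$$K'\nu(h+6r)\le7\varepsilon qr\le14\varepsilon\operatorname{opt}(J).\tag{3}$$
Undoing the steps in reverse order gives a cover of $I$.

### 5.4 The sum of the optima

Fix a $K$-thin cover $\mathcal C^0$ of $I$ from Theorem 6. For the analysis, we maintain a cover $\mathcal C$ of the current instance. During round $j$ it satisfies:

* **(a)** Every edge of a closed walk is $j$-good.
* **(b)** The open walks $P$ are assigned distinct open walks $P^0$ of $\mathcal C^0$. Each vertex of $P$ equals $p_i(v)$ for some vertex $v$ of $P^0$ and some $i\le j$.

Both properties persist when $j$ increases. Define
$$\Phi(\mathcal C)=\sum_{P\text{ closed}}|P|+(1+\varepsilon)\sum_{P\text{ open}}|P|.$$
Initially, apply Lemma 8 to the edges of the closed walks of $\mathcal C^0$. This gives (a), (b) and $\Phi\le(1+O(\varepsilon))\operatorname{opt}(I)$.

**Lemma 10.** *After a step there is a cover $\mathcal C'$ of $(Y',o,a')$ that satisfies (a), (b) and*
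$$\operatorname{opt}(J)+\Phi(\mathcal C')\le\Phi(\mathcal C)+O(\varepsilon)\operatorname{opt}(J).$$

*Proof.* Call an open walk $P$ *long* if $|P^0|\ge h$, and *short* otherwise. By (b), the vertex set of a short walk has diameter at most $h+2^{j+2}\le2h$.

If a long walk $P$ meets $C$, then $P^0$ meets $B(c,3r)$. That ball is covered by $(72m)^D$ balls of radius $h$. By thinness, at most $K'$ long walks meet $C$.

*Move the long walks out of $U$.* For each long walk $P$ that meets $C$, let $x$ and $y$ be its first and last visits to $C$, and put $p=p_j(x)$. Replace the subwalk $P[x,y]$ by the single vertex $p$. Add the closed walk $p,P[x,y],p$, and make its edges $j$-good by Lemma 8.

Every old arc is retained or replaced by a directed walk, so reachability is preserved. Property (b) is preserved because $p_j\circ p_i=p_j$.

Before Lemma 8 is applied, the total length grows by at most $2(d(x,p)+d(p,y))\le12r$ for each such walk. Thus $\Phi$ grows by at most $24K'r$ in all. No long walk now meets $U$.

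*Divide the family.* Call the short open walks that start in $C$ *inner*. Also call *inner* those edges of closed walks that have an end in $U$. All other open walks, and all other edges of closed walks, are *outer*.

Every point of $U$ is at distance less than $\rho-2h$ from $c$. Also $Y\cap B(c,\rho+2h)\subseteq C\cup Z$. Hence inner open walks lie in $C\cup Z$, and outer open walks avoid $U$.

An inner closed-walk edge has an end outside $N_j$. By (a) its length is at most $h$, so it lies in $C$.

Thus everything inner lies in $C\cup Z$, and everything outer lies in $Y'$. These two sets intersect in $Z$.

*Repair both sides.* The closed-walk edges at a vertex outside $Z$ are either all inner or all outer. So on each side, these edges have odd degree only at points of $Z$.

Apply Lemma 4 with the set $Z$ to the closed-walk edges of each side. On the outer side, replace the added edges by $j$-good walks in $Y'$ before taking Euler tours. The total added length is at most $6\operatorname{mst}(Z)$. On each side, any two points of $Z$ are now reachable from each other.

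*The inner family covers $J$.* Its open walks use their old tokens in $C$. All of $Z$ is reachable from the root of $J$. For $v\in U$, take a directed path from $o$ to $v$ in the family before the division. After its last vertex outside $U$, the path uses only inner arcs, and that vertex lies in $Z$. So $v$ is reachable too.

*The outer family $\mathcal C'$ covers $(Y',o,a')$.* For $v\in Y'$, take a directed path from $o$ to $v$ before the division. Each maximal run of inner arcs on it has both ends in $Z$, and so can be replaced by a directed walk on the outer side.

An outer open walk that started outside $C$ keeps its start. One that started at $v\in C$ is long and now starts at $p_j(v)$. There are at most $K'$ walks of the second kind, so $a'$ supplies their tokens.

The cover $\mathcal C'$ satisfies (a) and (b), and
$$\operatorname{opt}(J)+\Phi(\mathcal C')\le\Phi(\mathcal C)+24K'r+6\operatorname{mst}(Z).$$
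By (2) and $K'\le\varepsilon q$, the last two terms are $O(\varepsilon)\operatorname{opt}(J)$. ∎

Sum Lemma 10 over all steps. The final value of $\Phi$ is at least the optimum of the final instance. Therefore
$$(1-O(\varepsilon))\sum_k\operatorname{opt}(I_k)\le(1+O(\varepsilon))\operatorname{opt}(I).$$
Together with Lemma 9 and (3), this proves Theorem 7. ∎

## 6. Solving sparse instances

**Theorem 11.** *Let $I=(Y,o,a)$ be $\sigma$-sparse. A cover of cost at most $(1+O(\varepsilon))\operatorname{opt}(I)$ can be computed in time $2^{O(\omega^2)}L^{O(1)}$, where $\omega=\sigma\varepsilon^{-O(D)}$.*

We may assume $|Y|\ge2$.

### 6.1 A spanner of bounded treewidth

Let $H$ be the greedy $(1+\varepsilon)$-spanner of $Y$. It is built by scanning the pairs in order of increasing distance and adding $uv$ whenever the current graph has no $u$–$v$ path of length at most $(1+\varepsilon)d(u,v)$. The next argument adapts one of Filtser and Solomon [7].

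**Lemma 12.** *There is $\gamma=\varepsilon^{-O(D)}$ such that $w(H[S])\le\gamma\operatorname{mst}(S)$ for every $S\subseteq Y$.*

*Proof.* Consider a cycle of $H$ and its last inserted edge, which is a longest edge of the cycle. By the greedy rule, the cycle is more than $2+\varepsilon$ times as long as this edge. Hence each edge $uv$ of $H$ is the only $u$–$v$ path in $H$ of length at most $(1+\varepsilon)d(u,v)$.

The path metric of $H$ satisfies $d\le d_H\le2d$. By packing, $(S,d_H)$ has doubling dimension at most $4D$. Apply the light spanner theorem to $(S,d_H)$, and expand the resulting edges into shortest paths of $H$.

This gives a subgraph of $H$ of weight at most $\varepsilon^{-O(D)}\operatorname{mst}(S)$. For every edge $uv$ of $H[S]$, the subgraph contains a $u$–$v$ path of length at most $(1+\varepsilon)d(u,v)$. It therefore contains $uv$. ∎

Construct nets for $Y$ as in Section 5.1. Define a graph $G$ on $Y$ by replacing each edge $uv$ of $H$, of level $i$, with the edge $p_i(u)p_i(v)$. Each end moves by less than $2^{i+1}<\varepsilon d(u,v)/6$.

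**Lemma 13.** *The graph $G$ is a $(1+\varepsilon)^2$-spanner. A tree decomposition of $G$ with bags of size at most $\omega=\sigma\varepsilon^{-O(D)}$ can be found in polynomial time.*

*Proof.* **Stretch.** We show $d_G(x,y)\le(1+\varepsilon)^2d(x,y)$ by induction on $d(x,y)$. Let $uv$ be an edge on a shortest $x$–$y$ path in $H$. Its ends move by less than $d(x,y)$. By induction, each end is within $G$-distance $\varepsilon d(u,v)/3$ of its image. The image edge has length at most $(1+\varepsilon/3)d(u,v)$. Hence $d_G(u,v)\le(1+\varepsilon)d(u,v)$. Sum along the path.

**Separating a ball.** We use balls as separators, as in [13]. Fix $c\in Y$ and $r>0$. We claim that for some $\rho\in[r,2r]$, the edges of $G$ that leave $B(c,\rho)$ have at most
$$\beta=\big\lceil16\gamma\sigma+(384/\varepsilon)^D\big\rceil$$
distinct ends inside the ball.

An edge of $G$ that comes from level $i$ has length at most $2h_i=48\cdot2^i/\varepsilon$. Since the nets are nested, the ends of all edges longer than $r$ lie in a single net with separation greater than $\varepsilon r/48$. At most $(384/\varepsilon)^D$ of these ends lie in $B(c,2r)$.

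The edges of length at most $r$ with an end in $B(c,2r)$ come from edges of $H[Y\cap B(c,4r)]$. By Lemma 12 and sparsity, their total length is at most $2\gamma\cdot8\sigma r$. For $\rho$ uniform in $[r,2r]$, an edge of length $\ell$ leaves $B(c,\rho)$ with probability at most $\ell/r$. So for some $\rho$, at most $16\gamma\sigma$ of these edges leave the ball. This proves the claim. There are at most $n$ distinct balls to try.

**Balanced separators.** Put $k=2\cdot16^D(\beta+1)$, and let $W\subseteq Y$ have $k$ points. Choose a smallest ball $B(c,r)$ with $c\in Y$ that contains at least $\beta+1$ points of $W$.

The set $Y\cap B(c,2r)$ is covered by $16^D$ balls of radius $r/2$ centered in $Y$. By minimality of $r$, it contains at most $k/2$ points of $W$. The claim thus gives a set $S$ of at most $\beta$ vertices such that every component of $G-S$ contains at most $k-\beta-1$ points of $W$.

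**The decomposition.** We use the standard recursion [16]. It treats a connected vertex set $A$ whose set $\partial A$ of outside neighbors has fewer than $k$ elements. Start with $A=Y$.

If $|A\cup\partial A|\le k$, make this set a bag. Otherwise extend $\partial A$ by vertices of $A$ to a set $W$ of size $k$, and find its separator $S$. Make $W\cup(S\cap A)$ a bag, and recurse on each component $A'$ of $G[A\setminus(W\cup S)]$.

The set $\partial A'$ lies in this bag and has at most $\beta+(k-\beta-1)<k$ elements. Each bag contains a new vertex, so there are at most $n$ bags. Take $\omega=k+\beta$. ∎

### 6.2 A near-optimal solution with small multiplicities

Put $\mu=\kappa(4)\lceil\log_2(n/\varepsilon)\rceil$. An *admissible pair* $(x,f)$ consists of multiplicities $x(e)\in\{0,1,2\}$ on the edges of $G$ and nonnegative integer multiplicities $f$ on their two orientations, such that:

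* every vertex has even $x$-degree;
* $\operatorname{in}_f(v)\le\mu$, $\operatorname{out}_f(v)\le\mu$ and $\operatorname{out}_f(v)-\operatorname{in}_f(v)\le a(v)$ for all $v$;
* every vertex is reachable from $o$, using $f$-arcs forwards and $x$-edges in either direction.

Its cost is its total length, counted with multiplicity.

An admissible pair gives a cover of the same cost. Take Euler tours of the components of $x$, and decompose $f$ into cycles and paths so that $\max\{0,\operatorname{out}_f(v)-\operatorname{in}_f(v)\}$ paths start at each $v$.

**Lemma 14.** *Some admissible pair has cost at most $(1+O(\varepsilon))\operatorname{opt}(I)$.*

*Proof.* Take an optimal cover and a spanning arborescence among its arcs. Discard the open walks that contribute no arc to the arborescence. Fewer than $n$ open walks remain.

Close those of length less than $\varepsilon\operatorname{opt}(I)/n$, and then apply Lemma 5. The remaining open lengths lie in at most $\lceil\log_2(n/\varepsilon)\rceil$ dyadic ranges.

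Replace every arc by a shortest path of $G$. If an open walk had length in $[t,2t]$ and now visits $z$, then its start lies in $B(z,4t)$. By Lemma 5, at most $\mu$ open walks visit any one vertex.

Split off closed subwalks until all open walks are simple paths, and let $f$ count the arcs of these paths. Let $x$ count the edges of all closed walks, and repeatedly subtract 2 from any multiplicity above 2. The pair $(x,f)$ is admissible. Its cost is at most $(1+\varepsilon)^3(1+2\varepsilon)\operatorname{opt}(I)$. ∎

### 6.3 The dynamic program

We compute a cheapest admissible pair. Add $o$ to every bag. Convert the decomposition to the usual nice form, with root bag $\{o\}$, in which each edge is introduced exactly once, before either end is forgotten.

The state of a partial solution records:

* the parity of the $x$-degree, and the values $\operatorname{in}_f,\operatorname{out}_f\in\{0,\dots,\mu\}$, at each bag vertex;
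* the reachability relation among the bag vertices.

For each state we keep a cheapest partial solution. A vertex is introduced as isolated. When an edge is introduced, we try all its multiplicities and update the state. At a join, we add the degree data and take the transitive closure of the union of the two relations.

When a vertex $v$ is forgotten, we check its parity and token conditions. We also require that $v$ be reachable from another vertex of the current bag. At the root we check the parity and token conditions for $o$.

The reachability test is necessary. All edges at $v$, and at vertices forgotten below, have already been introduced. So for any simple path from $o$ to $v$, the part after its last bag vertex other than $v$ lies in the partial solution.

The test is also sufficient. It makes each $v\ne o$ reachable from $o$ or from a vertex forgotten higher up. Induction from the root then shows that every vertex is reachable from $o$.

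There are $2^{O(\omega^2)}\mu^{O(\omega)}$ states per bag. We have $\mu\le\varepsilon^{-O(D)}\ln n$ and $\omega\ge\varepsilon^{-D}$. Moreover $(\ln n)^t\le t!\,n$ for every positive integer $t$, by the exponential series. Hence $\mu^{O(\omega)}\le\omega^{O(\omega)}n$, and the running time is $2^{O(\omega^2)}L^{O(1)}$. With Lemma 14, this proves Theorem 11. ∎

## 7. Proof of Theorem 1

Form the instance $I$ of Lemma 3, so that $\operatorname{opt}(I)=\mathrm{OPT}$. Decompose it by Theorem 7, and solve each sparse instance by Theorem 11. Combining the resulting covers gives a cover of $I$ of cost at most
$$(1+O(\varepsilon))\sum_k\operatorname{opt}(I_k)+O(\varepsilon)\mathrm{OPT}\le(1+O(\varepsilon))\mathrm{OPT}.$$
Lemma 3 converts this cover into a feasible tree of no greater weight. Since $\omega=(2^D/\varepsilon)^{O(D)}$, the running time is as stated. ∎

**Scope.** Theorem 1 approximates the optimal degree-bounded tree in bounded dimension. It does not determine the worst-case ratio of that tree to the MST. For degree 3 in unbounded dimension, this ratio remains between $1.447$ [18] and $1.514$ [10]. The proof also needs $b(v)\ge2$, which is what allows any open walk to be closed. It does not cover instances with prescribed leaves.
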